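\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\OO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cQ{\mathcal{Q}}
\def\mm{\overline{\mathcal{M}}}
\def\Tn{\Theta_{\mathrm{null}}}
\def\age{\mathrm{age}}

\begin{document}
\title[Large subvarieties of the moduli space of even spin curves]{The birational type of large subvarieties of the moduli space of even spin curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $\cS_g^+$ be the coarse moduli space of smooth complex curves $C$ of genus $g$ with an even theta-characteristic $\eta$, and let $\pi:\cS_g^+\to\cM_g$ be the map forgetting $\eta$. Farkas \cite{F} proved that $\cS_g^+$ is of general type for $g>8$ and uniruled for $g<8$. In genus $8$ its Kodaira dimension is zero \cite{FV1}. According to a conjecture of Lang \cite{La}, a variety of general type should pass this property on to every subvariety not contained in a certain proper closed subset. We prove this for subvarieties of $\cS_g^+$ of codimension less than $(g-8)/2$, with an explicit closed subset. In a smaller range, still linear in $g$, we show that there are no exceptions.

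Let $\Tn\subset\cS_g^+$ be the divisor on which $H^0(C,\eta)\neq0$. For odd $g$, let $\mathfrak D_g\subset\cM_g$ be the Hurwitz divisor of curves with a pencil of degree $(g+1)/2$. For even $g$, let it be the Gieseker--Petri divisor for pencils of degree $(g+2)/2$. A variety is said to be of general type if its smooth projective models are.

\begin{theorem}\label{main}
An irreducible subvariety $Z\subset\cS_g^+$ of codimension $c$ is of general type in each of the following cases:
\begin{enumerate}
\item[(i)] $g>2c+8$ and $Z\not\subset\Tn\cup\pi^{-1}(\mathfrak D_g)$;
\item[(ii)] $g\geq10(c+3)$.
\end{enumerate}
\end{theorem}

For $c=0$, part (i) is the general type statement of \cite{F}, so the constant $8$ cannot be lowered. The range in (ii) has the right order of magnitude: the components of the preimage of the hyperelliptic locus are dominated by $\cM_{0,2g+2}$ and have codimension $g-2$. Thus the least codimension of a subvariety of $\cS_g^+$ which is not of general type lies between $g/10-3$ and $g-2$. We have not been able to determine its exact value.

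The same proof extends the theorem of Harris, Mumford and Eisenbud \cite{HM}, \cite{EH2}.

\begin{theorem}\label{mainmg}
An irreducible subvariety $Z\subset\cM_g$ of codimension $c$ is of general type if $g\geq4c+27$ and $Z\not\subset\mathfrak D_g$, or if $g\geq20(c+2)$.
\end{theorem}

The model for such statements is Weissauer's theorem \cite{W} on subvarieties of codimension at most $g-13$ in $\mathcal A_g$, refined by Cadorel \cite{Cad}. For curves, the closest earlier result we know is \cite[Theorem 1.3]{CG}, on the non-uniruledness of subvarieties of codimension $c$ in $\cM_g$ when $g\geq1250c+1$. The theorem of \cite{F} has been extended in another direction, to pointed spin curves, in \cite{FV2}.

We outline the proof. The argument of \cite{F} writes the canonical class as a combination of $\Tn$, a divisor of small slope and boundary divisors. When the Hurwitz divisor is used, one can subtract $\frac{g-8}{3g-3}\kappa$ and still have such a decomposition, where $\kappa=12\lambda-\delta$. To pass to a subvariety one has to subtract the determinant of its conormal bundle, which we bound as follows.

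\begin{theorem}\label{conormal}
Let $Z\subset\cM_g$ be irreducible of codimension $c<g-2$. There is a dense open subset $Z^0\subset Z$ with the following property. Let $f:S\to B$ be a semistable fibration whose general fibre lies in $Z^0$, let $W$ be a vertical divisor, and let $\cN\subset f_*\omega_f^{\otimes2}(W)$ be a subsheaf whose general fibre is the conormal space of $Z$. Then
$$\deg\cN\leq\frac{2c}{3(g-1)}\,\omega_f^2+\frac{c}{2(g-1)}\,\omega_f\cdot W.$$
\end{theorem}

The conormal bundle is Lagrangian in the space of quadratic differentials, and this prevents its elements from having many zeros of order three or more. In Section 1 we combine this observation with a variant of Xiao's method \cite{X} to prove Theorem \ref{conormal}. The closure of $Z$ may pass through the quotient singularities of the moduli space, and the extension theorems of \cite{HM} and \cite{Lu} do not apply to it. Section 2 supplies a stronger inequality of Reid--Tai type. These two results give a numerical criterion for general type in Section 3. In Section 4 we construct divisors of small slope that do not contain a given subvariety, and we finish the proofs.

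Divisor classes are taken on the stack $\mm_g$. We write $\delta_+=\sum_{i\geq1}\delta_i$ and $\delta=\delta_0+\delta_+$, and recall that $\kappa$ is ample and $\lambda$ is semiample. A semistable fibration is understood to be relatively minimal, with $S$ and $B$ smooth and projective.

\section{The conormal bundle of a subvariety of $\cM_g$}

In this section $Z\subset\cM_g$ is irreducible of codimension $c<g-2$, so that its general curve has no automorphisms. Let $Z^0\subset Z$ be a smooth dense open set of such curves; we shall shrink it finitely many times. For $[C]\in Z^0$ we denote by $N_C\subset H^0(C,2K_C)$ the conormal space of $Z$.

\subsection{The zeros of conormal differentials}

For a quadratic differential $q\neq0$, let $h(q)$ be the sum of the orders of those zeros of $q$ which have order at least $3$.

\begin{lemma}\label{zeros}
After shrinking $Z^0$, for every $[C]\in Z^0$ and every subspace $0\neq V\subset N_C$, a general $q\in V$ satisfies $h(q)\leq4(c-\dim V)$.
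\end{lemma}

\begin{proof}
Consider the stratum of pairs $(C,q)$ with zeros of orders $m_1,\dots,m_n$, of which $a$ are odd and $b$ are even. Let $\Lambda$ be an irreducible component of its intersection with the conormal bundle of $Z^0$. Let $\widehat C\to C$ be the smooth double cover on which $q=v^2$ for a holomorphic $1$-form $v$. By \cite{V}, the class of $v$ in the anti-invariant cohomology of $\widehat C$, relative to the preimage of the zeros of $q$, gives local coordinates on the stratum. This relative cohomology maps onto the symplectic space $H=H^1(\widehat C,\mathbb C)^-$. If $\widehat C$ is connected, then $\dim H=2g-2+a$ and the kernel has dimension $b$. Otherwise $a=0$, $\dim H=2g$ and the kernel has dimension $b-1$.

Let $\xi$ be a tangent vector to the stratum. Up to a non-zero constant, $\langle[v],\nabla_\xi[v]\rangle$ is the pairing of $v^2$ with the Kodaira--Spencer class of $\widehat C$, which is twice the pairing of $q$ with that of $C$ (compare \cite{BKN}). It therefore vanishes when $\xi$ is tangent to $\Lambda$. Taking the exterior derivative, we see that a general tangent space of $\Lambda$ has isotropic image in $H$. In both cases
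$$\dim\Lambda\leq g-1+\frac a2+b=3g-3-\sum_i\Bigl\lfloor\frac{m_i-1}2\Bigr\rfloor\leq3g-3-\frac{h(q)}4 .$$
There are finitely many $\Lambda$, so we may assume that all fibres of each $\Lambda\to Z^0$ have dimension at most $c-h(q)/4$. A dense open subset of $V$ lies in one such fibre.
\end{proof}

\noindent\emph{Proof of Theorem \ref{conormal}.}
We may assume $c>0$. Write $\omega=\omega_f$ and let $F$ be a fibre. The class $\omega$ is nef. For every horizontal irreducible curve $\Gamma$ we have $(\omega+\Gamma)\cdot\Gamma\geq0$, by adjunction and the Hurwitz formula.

Let $\cN_1\subset\dots\subset\cN_s=\cN$ be the Harder--Narasimhan filtration, with $\mathrm{rk}\,\cN_j=c_j$ and with graded pieces of slopes $\mu_1>\dots>\mu_s$. Write the fixed divisor of $f^*\cN_j\to\OO_S(2\omega+W)$ as $G_j+H_j$. Here $G_j$ collects the horizontal components of multiplicity $1$ or $2$, and $H_j$ collects all other components, with their multiplicities. Then $H_j\geq H_{j+1}$ and $H_s$ is vertical, and Lemma \ref{zeros} gives $H_j\cdot F\leq4(c-c_j)$. Put
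$$M_j=2\omega+W-H_j-\mu_jF,\qquad M_j'=M_j+2\omega .$$
The class $M_j-G_j$ is nef, since $\cN_j$ twisted by a $\mathbb Q$-divisor of degree $-\mu_j$ is nef, cf.\ \cite{X}. The class $G_j+2\omega$ is nef, since $G_j$ has multiplicities at most $2$. Hence $M_j'$ is nef and $M_1\cdot M_1'\geq0$.

The effective divisor $H_j-H_{j+1}$ has no component in common with $G_j$, so it meets $M_j$ non-negatively. Consequently
\begin{align*}
M_{j+1}\cdot M_{j+1}'-M_j\cdot M_j'
&=\bigl(H_j-H_{j+1}+(\mu_j-\mu_{j+1})F\bigr)\cdot(M_j+M_{j+1}')\\
&\geq(\mu_j-\mu_{j+1})\bigl(12(g-1)-8(c-c_j)\bigr)\\
&\geq12(g-1)\,\frac{c_j}c\,(\mu_j-\mu_{j+1}),
\end{align*}
where the last step uses $8c\leq12(g-1)$. As $W-H_s$ is vertical, its square is non-positive, and
$$M_s\cdot M_s'\leq8\omega^2+6\,\omega\cdot W-12(g-1)\mu_s .$$
Now $\deg\cN=c\mu_s+\sum_{j<s}c_j(\mu_j-\mu_{j+1})$. Adding the inequalities gives
$$\frac{12(g-1)}c\deg\cN\leq8\omega^2+6\,\omega\cdot W,$$
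as required. \hfill$\Box$

\subsection{Pencils on the general curve of $Z$}

\begin{lemma}\label{pencils}
Let $[C]\in Z$ be general.
\begin{enumerate}
\item[(a)] The base point free pencils of degree $e\leq g$ on $C$ form a variety of dimension at most $\max\{\rho,(\rho+c)/2\}$, where $\rho=2e-g-2$.
\item[(b)] Every theta-characteristic on $C$ satisfies $2h^0(C,\eta)\leq c+3$.
\end{enumerate}
\end{lemma}

Part (b) is due to Teixidor \cite{T}; we recover it along the way.

\begin{proof}
Stratify the space of base point free pencils of degree $e$ over $Z^0$ and apply generic smoothness. We may then assume that every such pencil $\varphi:C\to\mathbf P^1$ deforms along every tangent vector to $Z$. Put $A=\varphi^*\OO(1)$. The obstruction map $H^1(T_C)\to H^1(2A)$ is dual to multiplication by $d\varphi\in H^0(K_C+2A)$. Therefore
$$d\varphi\cdot H^0(K_C-2A)\subset N_C .$$
Take an irreducible family of pencils of dimension $j$, and let $i$ be the generic value of $h^0(K_C-2A)$ on it. Then $j\leq h^0(2A)-3=\rho+i$.

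A ramification divisor belongs to finitely many pencils. Indeed, it determines $2A$, and the Wronski map on $G(2,H^0(A))$ is finite, being a base point free projection of the Pl\"ucker embedding. So if $i>0$, the map $(\varphi,[s])\mapsto[d\varphi\cdot s]\in\mathbf P(N_C)$ has finite fibres, and $j+i\leq c$. This proves (a).

If $r=h^0(\eta)\geq2$, apply the last inequality to the base point free pencils in the moving part of $|\eta|$. Here $j=2r-4$ and $i\geq1$, which gives (b).
\end{proof}

\section{Automorphisms of stable limits}

Consider a degeneration of smooth curves of genus $g$ over a disc with coordinate $z$. After a base change $z=w^N$ it has a stable model, with central fibre $X$. The transformation $w\mapsto e^{2\pi\sqrt{-1}/N}w$ lifts to this model and induces an automorphism $\sigma$ of $X$. A node with local equation $xy=w^k$ has \emph{thickness} $k/N$. In this section $\delta_0$ and $\delta_+$ denote the sums of the thicknesses of the non-separating and of the separating nodes.

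The age of a linear map with eigenvalues $e^{2\pi\sqrt{-1}a_j}$, $0\leq a_j<1$, is $\sum a_j$. We write $\age(\sigma)$ for the age of $\sigma^*$ on $H^0(X,\omega_X^{\otimes2})$. For a component $\Gamma$ of $X$, let $m_\Gamma$ be the least $m>0$ such that $\sigma^m$ is the identity on $\Gamma$, and put
$$\Sigma=\sum_\Gamma\Bigl(1-\frac1{m_\Gamma}\Bigr)\deg(\omega_X|_\Gamma).$$

\begin{proposition}\label{local}
If $g\geq7$ and $\sigma\neq1$, then at least one of the following holds:
\begin{enumerate}
\item[(i)] $\delta_+\geq1/6$;
\item[(ii)] $X$ has a smooth elliptic component which meets the rest of $X$ in exactly two nodes, both non-separating and of thickness at least $1/4$;
\item[(iii)] $\displaystyle\age(\sigma)-\frac{g-7}{4(g-1)}\Sigma+\frac12\delta_0+6\delta_+\geq1$.
\end{enumerate}
\end{proposition}

For the proof we split the quantity
$$\Phi=\age(\sigma)-\tfrac14\Sigma+\tfrac12\delta_0+6\delta_+$$
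into contributions from the vertices and edges of a graph.

\subsection{The quotient graph}

Let $P$ be the preimage of the nodes in the normalization of $X$. A \emph{vertex} is a $\sigma$-orbit $v$ of components of the normalization. The automorphism $\sigma$ has order $m=m_\Gamma$ on $v$, and the quotient is a smooth connected curve, of genus $h$ say. On the quotient there are $p$ points $x$ lying below $P$ and $u$ further branch points $y$. Let $n_x\geq1$ and $n_y\geq2$ be the orders of the stabilizers. We say that $v$ has \emph{type} $(n_x,\dots;n_y,\dots)$. The degree of $\omega_X$ on $v$ is $m\chi$, where
$$\chi=2h-2+p+\sum_y(1-1/n_y)>0,$$
so that $\Sigma=\sum_v(m-1)\chi$. An \emph{edge} is an orbit of nodes. It is \emph{folded} if a power of $\sigma$ exchanges the two branches of one of its nodes. A folded edge has one end among the points $x$, and any other edge has two.

We compute the age by the method of Chevalley and Weil. For $t$ prime to $n$ set
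$$S_j(n,t)=\sum_{k=0}^{n-1}\frac kn\Bigl(\Bigl\{\frac{kt-j}n\Bigr\}-\frac{n-1}{2n}\Bigr),$$
where braces denote the fractional part. Let $L$ be $2K_v+P$ or $2K_v+2P$. In a linearizing coordinate $\zeta$ at a point with stabilizer of order $n$, the local sections of $L$ are spanned by the $\zeta^i(d\zeta/\zeta)^2$ with $i\geq j$. Here $j=2$ off $P$, while on $P$ we have $j=1$ or $j=0$ respectively. A section with eigenvalue $e^{2\pi\sqrt{-1}k/m}$ involves only exponents $i\equiv kt \pmod n$, for a unit $t$ attached to the point. The corresponding eigensheaf on the quotient therefore has degree $\frac1m\deg L-\sum\{\frac{kt-j}n\}$, the sum being over all points $x$ and $y$. In particular
\begin{equation}\label{rotation}
\sum t/n\in\mathbb Z .
\end{equation}
As $H^1(L)=0$, the age on $H^0(L)$ equals $\frac{m-1}{2m}h^0(L)-\sum S_j(n,t)$. The average of the two values of $h^0(L)$ is $\frac32m\chi$.

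Both $H^0(\omega_X^{\otimes2})$ and $\bigoplus_v H^0(2K_v+2P)$ contain $\bigoplus_v H^0(2K_v+P)$. The quotients are the permutation representations on the nodes and on $P$ respectively, and a cycle of length $k$ has age $(k-1)/2$. Hence
$$\age(\sigma)=\sum_v\Bigl(\frac34(m-1)\chi-\sum_x\frac{S_0+S_1}2-\sum_yS_2\Bigr)-\frac14\#\{\text{folded edges}\}.$$
We can now write $\Phi=\sum_v\Psi(v)+\sum_e\Psi(e)$, where
\begin{align*}
\Psi(v)&=\frac{m-1}2\chi-\sum_x\Bigl(\frac{S_0+S_1}2+\frac14-\frac1{2n_x}\Bigr)-\sum_yS_2,\\
\Psi(e)&=\begin{cases}
a_e\ell_e+\frac12-\frac1{2n}-\frac1{2n'}&\text{if $e$ has two ends, of orders $n,n'$,}\\
a_e\ell_e-\frac1{2n}&\text{if $e$ is folded, with end of order $n$.}
\end{cases}
\end{align*}
Here $\ell_e$ is the total thickness of the nodes in $e$, and $a_e$ is $6$ if they are separating and $\frac12$ otherwise.

Suppose $e$ consists of $k$ nodes. Then $\sigma^k$ acts on the tensor product of the cotangent lines of the two branches of such a node by $e^{2\pi\sqrt{-1}\ell_e}$. The order of this scalar divides $\mathrm{lcm}(n,n')$, or $n$ in the folded case. Thus $\Psi(e)\geq0$ for a folded edge, and for any other edge
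\begin{equation}\label{edge}
\ell_e\geq\frac1{\mathrm{lcm}(n,n')},\qquad
\Psi(e)\geq\frac12\Bigl(1-\frac1n\Bigr)\Bigl(1-\frac1{n'}\Bigr).
\end{equation}
A vertex with $m=1$ has $\Psi(v)=p/4$.

\subsection{The contribution of a vertex}

The permutation $k\mapsto kt-j$ of $\{0,\dots,n-1\}$ sends $0$ to the residue $b$ of $-j$. The rearrangement inequality, applied to the other values, gives $S_j\leq\frac{n^2-1}{12n}-\frac{b(b+1)}{2n^2}$. It follows that
\begin{equation}\label{vertexbound}
\Psi(v)\geq(m-1)\Bigl(h-1+\frac p2\Bigr)-\sum_x\theta(n_x)+\sum_y\phi(n_y),
\end{equation}
where
$$\theta(n)=\frac{n^2-4}{12n},\qquad
\phi(n)=\frac{m-1}2\Bigl(1-\frac1n\Bigr)-\frac{n^2-1}{12n}+\frac{(n-1)(n-2)}{2n^2}.$$
The function $\theta$ is increasing, and
\begin{equation}\label{phi}
\phi(2)=\tfrac{2m-3}8,\quad\phi(3)=\tfrac{3m-4}9,\quad\phi(4)=\tfrac{3m-4}8,\quad\phi(n)\geq\tfrac{2m-3}5\ \ (5\leq n\leq m).
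\end{equation}
For the last inequality, note that $\phi(n)\geq(1-\frac1n)\frac{6m-4-n}{12}$ when $n\geq4$. The right side is concave in $n$, so it suffices to check $n=5$ and $n=m$. In particular $\phi(n_y)\geq\phi(2)$ always, and $\phi(n_y)\geq\phi(3)$ if $n_y\geq3$. Put
$$\psi(m)=\frac m{15}+\frac1{3m}-\frac{19}{40}.$$

\begin{lemma}\label{vertex}
Let $v$ be a vertex with $m\geq2$ and $p\geq1$.
\begin{enumerate}
\item[(a)] Either $\Psi(v)\geq0$, or $v$ is a single elliptic tail with $n_x=m\in\{2,3,4,6\}$ and $\Psi(v)\geq-\frac13(1-\frac1m)$.
\item[(b)] If $h\geq1$ or $p\geq2$, then $\Psi(v)\geq\frac12$, except possibly in the following cases, where $h=0$:
$$\begin{array}{c|cccc}
\text{type}&(2,1;2)&(2,2;2,2)&(3,3;3)&(4,4;2)\\ \hline
m&2&2&3&4\\
\Psi(v)\geq&3/8&1/4&5/18&1/8
\end{array}$$
In the last three cases $v$ is an elliptic curve containing two points of $P$.
\item[(c)] If $n_x=m\geq7$ for some $x$, then $\Psi(v)\geq\psi(m)$.
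\end{enumerate}
\end{lemma}

\begin{proof}
We use (\ref{vertexbound}) and (\ref{phi}) throughout.

\emph{The case $h\geq1$ or $p\geq3$.} Here $\Psi(v)\geq\frac{m-2}4+\frac1m$, which is at least $\frac12$ and at least $\psi(m)$.

\emph{The case $h=0$, $p=2$.} Now $u\geq1$, so
$$\Psi(v)\geq\phi(2)-2\theta(m)=\frac m{12}+\frac2{3m}-\frac38 .$$
This is at least $\psi(m)$, and it exceeds $\frac12$ for $m\geq10$.

For $m=2$ we have $\Psi(v)\geq\frac u8+\frac14\#\{x:n_x=1\}$, and the number of branch points is even. This leaves the first two types in the table. For $m=3$ we have $\Psi(v)\geq\frac{5u}9-\sum\theta(n_x)$, which leaves the third.

Let $m\geq4$. Unless $u=1$ and $n_y=2$, we get $\Psi(v)\geq1-\frac12$ for $m=4$, and $\Psi(v)\geq\frac m6+\frac2{3m}-\frac49>\frac12$ for $m\geq5$. So suppose $u=1$, $n_y=2$ and $m\in\{4,6,8\}$. By (\ref{rotation}) the two orders $n_x$ are $(1,2)$, $(3,6)$, $(4,4)$ or $(8,8)$. The first two give $\Psi(v)\geq\frac78$ and $\Psi(v)\geq\frac{13}{24}$. The third gives $\frac18$ for $m=4$ and $\frac98$ for $m=8$. In the fourth, (\ref{vertexbound}) gives only $\frac38$. However, by (\ref{rotation}) one of the two points has $t=3$ or $t=5$. At that point $\frac12(S_0+S_1)=\pm\frac1{16}$, whereas we used the bound $\frac7{16}$. Hence $\Psi(v)\geq\frac34$.

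\emph{The case $h=0$, $p=1$, $u\geq3$.} For $m=2$ we have $\Psi(v)\geq\frac u8-\frac12$. This is negative only for the elliptic tail $(2;2,2,2)$, where it equals $-\frac18$. For $m=3$ we have $\Psi(v)\geq\frac{19}{36}$. For $m\geq4$ we have $\Psi(v)\geq\frac m6+\frac1{3m}-\frac58$, which is positive and exceeds $\psi(m)$.

\emph{The case $h=0$, $p=1$, $u=2$.} Let $n_1\leq n_2$ be the orders $n_y$. If $n_2\geq5$, then
$$\Psi(v)\geq\frac{2m-3}8+\frac{2m-3}5-\frac{m-1}2-\theta(m)=\psi(m),$$
which is positive for $m\geq7$. For $m=5$ we have $n_1=n_2=5$ and $\Psi(v)\geq\frac9{20}$. For $m=6$ we have $\phi(6)=\frac{15}8$ and $\Psi(v)\geq\frac1{18}$.

If $n_2\leq4$, put $n=\mathrm{lcm}(n_1,n_2)$, so that $n_x\mid n\mid m$ by (\ref{rotation}). For $m=n$ the bounds are
$$\begin{array}{c|ccccc}
(n_1,n_2)&(2,3)&(2,4)&(3,3)&(3,4)&(4,4)\\ \hline
\Psi(v)\geq&-19/72&-1/8&-1/36&13/12&1/4
\end{array}$$
and for $m\geq2n$ each of them increases by at least $\frac12$. The type $(1;3,3)$ has $\Psi(v)>0$. The remaining negative entries belong to the elliptic tails $(6;2,3)$, $(4;2,4)$ and $(3;3,3)$, and they satisfy (a). Finally, $n_x=m\geq7$ forces $m=12$, and $\frac{13}{12}>\psi(12)$.
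\end{proof}

\noindent\emph{Proof of Proposition \ref{local}.}
Suppose that (i) and (ii) fail. Consider an elliptic tail as in Lemma \ref{vertex}(a). Its node has thickness less than $\frac16$, so by (\ref{edge}) the other end of its edge has order $n'\geq3$, and then $\Psi(e)\geq\frac13(1-\frac1m)$. We group each such tail with its edge. If $X$ is singular, all terms of $\Phi$ are now non-negative.

Assume first that every vertex has $m\geq2$. Then $\Sigma\geq g-1$, so the left side of (iii) is at least $\Phi+\frac32$. It remains to show that $\Phi\geq-\frac12$ when $X$ is smooth. This follows from (\ref{vertexbound}) and (\ref{phi}) if $h\geq1$, if $u\geq4$, or if $u=3$ and two of the $n_y$ are at least $5$. In the remaining case $h=0$, $u=3$, and $m$ is the least common multiple of two integers not exceeding $4$. Then $2g-2=m\chi<12$, contrary to $g\geq7$.

Assume next that some vertex has $m=1$. We show that $\Phi\geq1$, which implies (iii). Let $T$ be a connected component of the subgraph spanned by the vertices with $m\geq2$. Let $\nu\geq1$ be the number of edges joining $T$ to vertices with $m=1$. Each of these edges is a single node, its end in $T$ has $n_x=m$, and its other end contributes $\frac14$ to $\Phi$.

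If $\nu=1$, the node is separating. Since (i) fails, the adjacent vertex of $T$ has $m\geq7$. The edge contributes at least $\frac{11}{2m}$, so
$$\Phi\geq\frac14+\frac{11}{2m}+\psi(m)=\frac m{15}+\frac{35}{6m}-\frac9{40}\geq2\sqrt{\frac7{18}}-\frac9{40}>1 .$$

If $\nu\geq2$, it suffices to find a contribution of $\frac12$ inside $T$. By Lemma \ref{vertex}(b) we may assume that $p\leq2$ at all vertices of $T$. Then $T$ is a path, and we may assume that all its vertices occur in the table in (b). A single vertex would be an elliptic curve with two nodes of thickness at least $\frac14$, giving (i) or (ii). So $T$ contains two adjacent vertices. If neither has type $(4,4;2)$, they contribute at least $\frac12$. If one has this type, let $n'$ be the order of the other end of their common edge. By (\ref{edge}), the two vertices and the edge contribute at least
$$\tfrac18+\tfrac38\ \ (n'=1),\qquad\tfrac18+\tfrac14+\tfrac3{16}\ \ (n'=2,3),\qquad\tfrac18+\tfrac18+\tfrac9{32}\ \ (n'=4).$$
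Each sum is at least $\frac12$. \hfill$\Box$

\section{The canonical class of a subvariety}

\subsection{Families of spin curves}

We use Cornalba's compactification \cite{C}. A limit of smooth spin curves consists of a stable curve blown up at some of its nodes, a line bundle $\eta$ of degree $1$ on each exceptional component, and a map $\eta^{\otimes2}\to\omega$ which is an isomorphism away from these components. In a generically smooth family over a curve, $\alpha_0$ counts the nodes that are not blown up, with their thicknesses. For $r=0$, the following inequality also follows from the computation of the class of $\Tn$ in \cite{F}.

\begin{lemma}\label{theta}
In a complete one-parameter family of spin curves whose general member is smooth with $h^0(\eta)=r$, we have
$$\alpha_0\leq4\lambda+\frac{4r}{g-1}\kappa .$$
\end{lemma}

\begin{proof}
Let $f:S\to B$ be the minimal resolution of the total space and $L$ the pull-back of $\eta$. Then $\omega_f=2L+V$, where $V$ is effective and supported on the chains of $(-2)$-curves. Over a node which is not blown up, $V$ has degree zero on each curve of the chain, so $V=0$ there. Over a blown-up node of thickness $k$, the coefficients $0=v_0,v_1,\dots,v_k=0$ of $V$ have one second difference equal to $-2$ and the others equal to $0$. Being integers, they are $v_i=\min(i,k-i)$, and the chain contributes $-k$ to $V^2$. Thus $V^2=\alpha_0-\delta$ and $\omega_f\cdot V=0$. Riemann--Roch and relative duality give
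$$\frac{\alpha_0-4\lambda}8=\lambda+\frac12L\cdot(L-\omega_f)=\deg Rf_*L\leq\deg f_*L+\deg f_*(\omega_f-L).$$
Both bundles on the right have rank $r$. If $\mu$ is the maximal slope of $f_*L$, then $L-\mu F$ is the sum of a nef and an effective class. Intersecting with $\omega_f$ gives $\mu\leq\kappa/(4g-4)$. The same bound holds for $f_*(\omega_f-L)$, and the lemma follows.
\end{proof}

\subsection{A criterion for general type}

Let $Z$ be an irreducible subvariety of $\cS_g^+$ or of $\cM_g$. We call a class on $\mm_g$ \emph{$Z$-effective} if it is a limit of classes of effective $\mathbb Q$-divisors not containing the image of $Z$. These classes form a closed convex cone, which contains $\lambda$, $\kappa$ and all $\delta_i$. A rational class which is the sum of a $Z$-effective class and an ample class is represented by such a divisor. For $\gamma\geq0$ put
$$D(\gamma)=(12-\gamma)\lambda-\delta_0-\gamma\delta_+ .$$
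Note that $D(0)=\kappa+\delta_+$.

\begin{theorem}\label{criterion}
Suppose that $Z$ has codimension $c$ with $2c\leq g-7$, and that $D(\gamma)$ is $Z$-effective for some $\gamma>0$. Then $Z$ is of general type in the following cases:
\begin{enumerate}
\item[(a)] $Z\subset\cS_g^+$ and $\displaystyle\frac{2c+6r}{3(g-1)}<\frac32-\frac7\gamma$, where $r$ is the generic value of $h^0(\eta)$ on $Z$;
\item[(b)] $Z\subset\cM_g$ and $\displaystyle\frac{2c}{3(g-1)}<2-\frac{11}\gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: an auxiliary divisor.} Put $t=2c/(3g-3)$. We have
\begin{align*}
11\lambda-\tfrac32\delta_0-7\delta_+&=\tfrac7\gamma D(\gamma)+\bigl(\tfrac32-\tfrac7\gamma\bigr)(\kappa+\delta_+),\\
13\lambda-2\delta_0-11\delta_+&=\tfrac{11}\gamma D(\gamma)+\bigl(2-\tfrac{11}\gamma\bigr)(\kappa+\delta_+).
\end{align*}
So for a small rational $\epsilon>0$ there is an effective $\mathbb Q$-divisor $A$ on $\mm_g$, not containing the image of $Z$, of class
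$$A\equiv\begin{cases}
(11-\epsilon)\lambda-\frac32\delta_0-7\delta_+-\bigl(t+\frac{2r}{g-1}\bigr)\kappa&\text{in case (a),}\\
(13-\epsilon)\lambda-2\delta_0-7\delta_+-t\kappa&\text{in case (b).}
\end{cases}$$

We claim that $A$ has multiplicity at least $4$ along the unramified gluing map $\mm_{1,2}\times\mm_{g-2,2}\to\mm_g$. The source is covered by curves $R$ obtained by attaching a fixed curve to a pencil of plane cubics at two base points. We have $R\cdot\lambda=1$, $R\cdot\delta_0=10$ and $R\cdot\delta_+=0$, so $R\cdot A\leq-4$. The conormal bundle restricts to $\OO(1)^{\oplus2}$ on $R$. If an integral multiple $aA$ has multiplicity $k$, its leading term is a non-zero section of $\mathrm{Sym}^k(\OO(1)^{\oplus2})\otimes\OO_R(aA)$ for general $R$. Hence $k\geq4a$, as claimed.

\emph{Step 2: complete intersection curves.} Let $Y$ be any normal projective variety birational to $Z$, and let $B_0\subset Y$ be a general complete intersection curve of very ample divisors. We shall prove that
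\begin{equation}\label{curves}
K_Y\cdot B_0\geq\epsilon\,\lambda\cdot B_0 .
\end{equation}
Choose a dense open set $U\subset Y$ which is \'etale over the open set given by Theorem \ref{conormal} for the image of $Z$ in $\cM_g$. We also require that the image of $U$ miss $A$, and in case (a) that $h^0(\eta)=r$ on $U$. The curve $B_0$ is smooth and lies in the smooth locus of $Y$. It meets $Y\setminus U$ transversally, at general points of the divisorial components.

Near such a point $b$, the family of curves over $U$ extends to a stable family on a cover $Y'=\{w^N=z\}$, where $z$ is an equation of the divisor. This defines $X$ and $\sigma$ as in Section 2. If $\sigma=1$, the stable family descends to $Y$ near $b$. Let $E$ be the sum of the divisorial components for which $X$ is singular or $\sigma\neq1$.

Choose a Galois cover $B\to B_0$ of degree $d$, with sufficiently divisible ramification over these points, and let $f:S\to B$ be the resulting semistable fibration. In case (a) the theta-characteristic is a line bundle over $\mathbb C(B_0)$, by Tsen's theorem, and we choose $B$ so that it extends to a family of spin curves. Intersection numbers of $B_0$ with classes on the moduli stack are those of $B$ divided by $d$.

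The logarithmic cotangent bundle of $\mm_g$ pulls back to $f_*\omega_f^{\otimes2}$, whose determinant has class $13\lambda-\delta$. The codifferential of the moduli map is a generically surjective homomorphism
\begin{equation}\label{codiff}
f_*\omega_f^{\otimes2}\longrightarrow\Omega_Y(\log E)|_B .
\end{equation}
It is regular over $E$ because $Y'\to Y$ is logarithmically \'etale.

Let $I\subset E\cap B_0$ be the set of points where $\sigma\neq1$ and Proposition \ref{local}(iii) holds. At a point of $B$ over $b\in I$, with ramification index $N$, choose a local basis $q_j$ of $f_*\omega_f^{\otimes2}$ and integers $0\leq a_j<N$ such that the sections $w^{-a_j}q_j$ are invariant under the inertia group. Then $\sum a_j=N\age(\sigma)$. In a basis pulled back from $Y$, the image of $w^{-a_j}q_j$ under (\ref{codiff}) has invariant coefficients of order greater than $-N$, so it is regular. Hence (\ref{codiff}) extends to the bundle $\cQ\supset f_*\omega_f^{\otimes2}$ obtained by adjoining these sections at all points over $I$.

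A subgroup of order $N/m_\Gamma$ of the inertia group fixes the component $\Gamma\subset X$ pointwise. The order of an invariant section along $\Gamma$ is therefore divisible by $N/m_\Gamma$. Thus $w^{-a_j}q_j$ has a pole of order at most $N(1-1/m_\Gamma)$ along $\Gamma$. Since $\omega_f$ has degree zero on the $(-2)$-curves, we obtain $\cQ\subset f_*\omega_f^{\otimes2}(W)$ for a vertical divisor $W$ with $\omega_f\cdot W=d\sum_{b\in I}\Sigma_b$. Applying Theorem \ref{conormal} to the kernel of $\cQ\to\Omega_Y(\log E)|_B$, we find
\begin{equation}\label{global}
(K_Y+E)\cdot B_0\geq(13\lambda-\delta-t\kappa)\cdot B_0+\sum_{b\in I}\Bigl(\age(\sigma_b)-\frac{g-7}{4(g-1)}\Sigma_b\Bigr).
\end{equation}

\emph{Step 3: removing the logarithmic poles.} By the choice of $A$, and by Lemma \ref{theta} in case (a),
$$(13\lambda-\delta-t\kappa)\cdot B_0\geq\bigl(\epsilon\lambda+A+\tfrac12\alpha+\tfrac12\delta_0+6\delta_+\bigr)\cdot B_0,$$
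where $\alpha=\alpha_0$ in case (a) and $\alpha=\delta_0$ in case (b). Apart from $\epsilon\lambda$, the right side is a sum of non-negative local terms. To deduce (\ref{curves}) from (\ref{global}), it suffices to check that every $b\in E\cap B_0$ contributes at least $1$ in total.

For $b\in I$ this is Proposition \ref{local}(iii). If $\sigma\neq1$ and $b\notin I$, then (i) or (ii) holds. In the first case $6\delta_+$ contributes at least $1$, and in the second $A$ does, by Step 1.

If $\sigma=1$, then $X$ is singular and all thicknesses are integers. We are done unless $X$ has a single node, which is non-separating and of thickness $1$. In case (b) such a node contributes $\frac12+\frac12$. In case (a), the family over $B_0$ has smooth total space near $b$ and irreducible central fibre, so $\eta$ extends to a square root of the relative dualizing sheaf. The node is therefore not blown up, and it again contributes $\frac12+\frac12$. This proves (\ref{curves}).

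\emph{Step 4: bigness.} Let $Y_0$ be a smooth projective model of $Z$ with a morphism to the coarse space of $\mm_g$, and put $n=\dim Z$. On $Y_0$ the class $\lambda$ is semiample and big. Let $a>0$ be rational with $K_{Y_0}+a\lambda$ big. The class $a\lambda$ is represented by a klt boundary, so by \cite{BCHM} there is a log canonical model $Y$. On it $H=K_Y+a\lambda$ is ample, and $H^n=\mathrm{vol}(K_{Y_0}+a\lambda)$. By (\ref{curves}) and the Khovanskii--Teissier inequality on a common resolution,
$$H^n\geq\epsilon\,\lambda\cdot H^{n-1}\geq\epsilon\,(\lambda^n)^{1/n}(H^n)^{1-1/n}.$$
Thus $\mathrm{vol}(K_{Y_0}+a\lambda)\geq\epsilon^n\lambda^n>0$, independently of $a$. Let $a_0\geq0$ be the infimum of these $a$. By continuity of the volume, $K_{Y_0}+a_0\lambda$ is big. Since bigness is an open condition, $a_0=0$.
\end{proof}

\section{Divisors of small slope avoiding a subvariety}

We recall two formulas from \cite{HM} and \cite[Theorems 1 and 2]{EH2}. For odd $g$, the closure of $\mathfrak D_g$ has class a positive multiple of
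\begin{equation}\label{hurwitz}
(g+3)\lambda-\frac{g+1}6\delta_0-\sum_{i\geq1}i(g-i)\delta_i .
\end{equation}
For $g=2k-2$, it has class a positive multiple of
\begin{equation}\label{petri}
(6k^2+k-6)\lambda-k(k-1)\delta_0-\sum_{i\geq1}b_i\delta_i,\qquad b_i\geq b_1=(2k-3)(3k-2).
\end{equation}
Put $\gamma_0=6(g-1)/(g+1)$, so that
\begin{equation}\label{thresholds}
\frac32-\frac7{\gamma_0}=\frac{g-8}{3(g-1)},\qquad2-\frac{11}{\gamma_0}=\frac{g-23}{6(g-1)}.
\end{equation}
When $Z\subset\mathfrak D_g$ we use the Hurwitz divisor in a larger genus. The device of adding general nodes in order to leave this divisor comes from work on Green's conjecture, see \cite{A}.

\begin{proposition}\label{moving}
Let $Z\subset\cM_g$ be irreducible of codimension $c$, with $g\geq10(c+3)$. Then $D(\gamma)$ is $Z$-effective for
$$\frac1\gamma=\frac1{\gamma_0}\Bigl(1+\frac{4(c+1)}{3(g-1)}\Bigr).$$
\end{proposition}

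\begin{proof}
Choose $k\in\{c,c+1\}$ such that $G=g+k$ is odd, and write $G=2d-1$. Let $\xi_1:\mm_{g,k}\to\mm_G$ attach a fixed elliptic tail at each marked point, and let $\xi_2:\mm_{g,2k}\to\mm_G$ glue the marked points in pairs. Take a general $[C]\in Z$ with general marked points. We claim that its images under $\xi_1$ and $\xi_2$ lie outside $\overline{\mathfrak D}_G$.

Suppose the first image lies in $\overline{\mathfrak D}_G$. It then carries a limit $\mathfrak g^1_d$, whose $C$-aspect has a section vanishing twice at each marked point \cite{EH1}. If $b$ of the marked points are base points, we obtain a base point free pencil of degree $e\leq d-b$ ramified at the other $k-b$.

Suppose the second image lies in $\overline{\mathfrak D}_G$. It then carries a torsion-free sheaf of rank one and degree $d$ with two independent sections. The subsheaf they generate is the direct image of a line bundle on the normalization at some number $b$ of the nodes. This gives a base point free pencil on $C$ of degree $e\leq d-b$ identifying the other $k-b$ pairs.

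In either case, since the points are general, the base point free pencils of some degree $e\leq d-b$ form a family of dimension at least $k-b$. But $2e-g-2\leq k-1-2b$ and $c\leq k$, so this contradicts Lemma \ref{pencils}(a). The claim follows.

Next we descend to $\mm_g$. Let $p:\mm_{g,n}\to\mm_g$ be the projection, and let $\omega_j=\psi_j-\sum_{S\ni j}\delta_{0:S}$ be the nef class pulled back from $\mm_{g,1}$ by means of the $j$-th point. Define
$$\Pi(E)=(2g-2)^{-n}\,p_*(E\cdot\omega_1\cdots\omega_n).$$
If an effective divisor $E$ does not contain the fibre over $[C]$, then its intersection with $n$ general very ample divisors misses that fibre. Approximating the $\omega_j$ by ample classes, we conclude that $\Pi(E)$ is $Z$-effective. The map $\Pi$ is a left inverse of $p^*$. Moreover $\Pi(\omega_j)=\kappa/(2g-2)$, while $\Pi(\delta_{0:S})$ equals $\kappa/(2g-2)^2$ for $|S|=2$ and vanishes for $|S|>2$.

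Normalize the class of $\overline{\mathfrak D}_G$ so that $\delta_0$ has coefficient $-1$. By (\ref{hurwitz}), its pull-back under $\xi_1$ is
$$\frac{6(G+3)}{G+1}\lambda-\delta_0+\frac6{G+1}\Bigl((G-1)\sum_j\omega_j+\sum_S|S|(|S|-1)\delta_{0:S}\Bigr)-\cdots,$$
where each boundary divisor lying over $\Delta_i$, $1\leq i\leq g/2$, is subtracted with coefficient at least $6i(G-i)/(G+1)$. This coefficient is at least $\gamma_0$. For $i\geq10$ it is at least $36>\gamma_0+30$, because $G\geq30$. Applying $\Pi$ and adding non-negative multiples of $\lambda$, $\kappa$ and the $\delta_i$, we obtain the $Z$-effective class
\begin{equation}\label{tails}
D(\gamma_0)+\frac{3k}{g-1}D(0)-30\sum_{i\geq10}\delta_i .
\end{equation}

For $\xi_2$ we first add boundary divisors $\Delta_i$, $i\geq1$, to reach the class $\frac{6(G+3)}{G+1}\lambda-\delta$. Since
$$\xi_2^*\delta=p^*\delta-\sum_j\omega_j-\sum_S(|S|-1)\delta_{0:S},$$
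the class $\Pi(\xi_2^*\delta)$ equals $\delta-\bigl(\frac k{g-1}+\frac{k(2k-1)}{(2g-2)^2}\bigr)\kappa$. As $k\leq(g-20)/10$, we get the $Z$-effective class
$$a\lambda-b\delta=(12-\gamma_0)\lambda-\delta+\tau\kappa,\qquad\tau=\frac{21k}{20(g-1)}.$$
Here $12b-a=\gamma_0$. The same bound on $k$ gives $(g+1)(1+\tau)\leq\frac98(g-1)$, that is, $a/b\leq20/3$.

An effective divisor of class $a'\lambda-\sum b_i'\delta_i$ with no boundary components satisfies $b_1'\geq12b_0'-a'$, as one sees from a pencil of elliptic tails. By \cite[Theorem 1.1]{FP} it also satisfies $b_i'\geq(6i+18)b_0'-(i+1)a'$ for $2\leq i\leq9$. For $a/b\leq20/3$ and $i\leq9$ we have $(6i+18)b-(i+1)a\geq12b-a$. So, removing boundary components from the divisors that approximate $a\lambda-b\delta$, we may replace the coefficients of $\delta_1,\dots,\delta_9$ by $-\gamma_0$. Since $b\geq1>\gamma_0-5$, the class
\begin{equation}\label{nodes}
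D(\gamma_0)+\tau D(0)+5\sum_{i\geq10}\delta_i
\end{equation}
is $Z$-effective.

Add (\ref{tails}) and (\ref{nodes}) with weights $\frac17$ and $\frac67$. The result is $D(\gamma_0)+\frac{93k}{70(g-1)}D(0)$. Hence $D(\gamma_0)+xD(0)$ is $Z$-effective for $x=\frac{4(c+1)}{3(g-1)}$, and this class equals $(1+x)D\bigl(\gamma_0/(1+x)\bigr)$.
\end{proof}

\noindent\emph{Proof of Theorems \ref{main} and \ref{mainmg}.}
In every case $2c\leq g-7$, so we may use Theorem \ref{criterion}.

Suppose first that the image of $Z$ is not contained in $\mathfrak D_g$, and in the spin case that $r=0$. For odd $g$ the class $D(\gamma_0)$ is $Z$-effective by (\ref{hurwitz}). By (\ref{thresholds}), the two conditions of Theorem \ref{criterion} read $2c<g-8$ and $4c<g-23$, and they hold under our hypotheses. For even $g$, formula (\ref{petri}) allows $\gamma=\frac{2(g-1)(3g+2)}{g(g+2)}$, and then
\begin{align*}
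\frac32-\frac7\gamma&=\frac{2g^2-17g-6}{2(g-1)(3g+2)}>\frac{g-10}{3(g-1)},\\
2-\frac{11}\gamma&=\frac{g^2-26g-8}{2(g-1)(3g+2)}>\frac{g-27}{6(g-1)}.
\end{align*}
Since $g$ is even, $g>2c+8$ means $2c\leq g-10$. This proves Theorem \ref{main}(i) and the first assertion of Theorem \ref{mainmg}.

For arbitrary $Z$ we take $\gamma$ from Proposition \ref{moving}. By (\ref{thresholds}), the two conditions become
$$2c+6r+\frac{14(g+1)}{3(g-1)}(c+1)<g-8,\qquad4c+\frac{44(g+1)}{3(g-1)}(c+1)<g-23 .$$
For $g\geq30$ the two fractions are less than $5$ and $16$ respectively, and $6r\leq3c+9$ by Lemma \ref{pencils}(b). The first condition therefore holds for $g\geq10(c+3)$, and the second for $g\geq20(c+2)$. \hfill$\Box$

\medskip

We end with the case of divisors.

\begin{corollary}
For $g\geq10$, all but finitely many prime divisors of $\cS_g^+$ are of general type. For $g\geq40$ all of them are, including the components of $\Tn$.
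\end{corollary}

\begin{proof}
For $g\geq11$ this is Theorem \ref{main} with $c=1$. In genus $10$, the divisor of curves lying on $K3$ surfaces has class $7\lambda-\delta_0-\sum b_i\delta_i$ with all $b_i\geq5$, see \cite{FP}. Since $\frac2{27}<\frac32-\frac75$, Theorem \ref{criterion} applies with $\gamma=5$ to every prime divisor contained neither in its preimage nor in $\Tn$.
\end{proof}

\end{document}
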